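\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SDiff}{\mathrm{SDiff}}
\newcommand{\dv}{\mathop{\mathrm{div}}\nolimits}

\begin{document}

\title{Real Calabi--Yau manifolds and approximation of loops by rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{Keywords: real rational curve, Calabi--Yau manifold, algebraic approximation, volume preserving diffeomorphism.}
\footnotetext{AMS Classification: 14P05, 14J32, 14E07, 58D05.}}

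\noindent{\bf Abstract:}

We give a finite criterion for a group of real analytic volume preserving diffeomorphisms of the sphere to be dense. We then use it to construct, in every dimension $n\geq 3$, a real Calabi--Yau manifold such that every smooth loop in its real locus is a $C^\infty$ limit of real rational curves. This approximation property, which holds for rationally connected varieties, therefore does not characterize them. It does not even imply uniruledness.

\section*{Introduction}

Let $X$ be a smooth, projective and geometrically connected variety over $\R$, with non-empty real locus $X(\R)$. We say that $X$ has the {\it loop approximation property} if every smooth map $\PP^1(\R)\to X(\R)$ is a limit, in the $C^\infty$ topology, of maps induced by real morphisms $\PP^1\to X$.

Bochnak and Kucharz proved this property for varieties which are rational over $\R$ \cite{BK1}, and conjectured that a surface satisfying such a Weierstrass theorem has to be rational \cite{BK2}. Benoist and Wittenberg disproved their conjecture by means of cubic surfaces, and asked whether all rationally connected varieties have the property \cite{BW}; see also \cite{KM2}. Wu has recently shown that they do (\cite{Wu}, Corollary 13; see \cite{DGX} for complex analogues).

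This leaves the converse: is a variety with the loop approximation property rationally connected? The answer is positive for the stronger {\it tight approximation} property of \cite{BW}. To our knowledge, all the varieties for which loop approximation has been established so far are rationally connected. We show that the converse is nevertheless false. By a {\it Calabi--Yau manifold} we mean a smooth projective variety whose complex locus is simply connected and has trivial canonical bundle.

\begin{theo}
\label{thA}
For every $n\geq 3$, there is a Calabi--Yau manifold $X$ of dimension $n$, defined over $\Q$, such that $X(\R)$ is diffeomorphic to the sphere $S^n$ and every smooth map $\PP^1(\R)\to X(\R)$ is a $C^\infty$ limit of morphisms $\PP^1\to X$ defined over $\Q$.
\end{theo}

A variety with trivial canonical bundle is not uniruled. Hence:

\begin{cor}
In every dimension $n\geq 3$, the loop approximation property implies neither rational connectedness nor uniruledness.
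\end{cor}

The conclusion does not change if one allows all real curves as sources, or all varieties up to a given dimension. Call a map between real loci {\it regular} if it is induced by a rational map which is defined at every real point.

\begin{theo}
\label{thB}
Let $w\geq 1$ and $n\geq 6w$. The manifold $X$ of Theorem \ref{thA} can be chosen so that, for every smooth real variety $W$ of dimension at most $w$ with compact real locus, every smooth map $W(\R)\to X(\R)$ is a $C^\infty$ limit of regular maps.
\end{theo}

When $W$ is a smooth projective curve, these regular maps are induced by morphisms $W\to X$.

A Calabi--Yau manifold has no free rational curves, so the deformation methods used for rationally connected varieties are not available. Instead, we move a single curve by birational transformations. Our manifolds are hypersurfaces of degree $(2,\dots,2)$ in $(\PP^1)^{n+1}$. They carry $n+1$ birational involutions, studied in \cite{CO}. We choose them close to a hypersurface whose only real point is a node, and we prove the following (see Theorem \ref{thX}).

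\begin{theo}
\label{thC}
For the manifolds $X$ of Theorems \ref{thA} and \ref{thB}, these involutions act on $X(\R)$ by diffeomorphisms. The closure of the group they generate contains every diffeomorphism which is isotopic to the identity through diffeomorphisms preserving the canonical volume form.
\end{theo}

For rational surfaces, a density theorem of this kind was proved by Koll\'ar and Mangolte \cite{KM1}. There, the birational group contains continuous families of transformations, whereas our group is finitely generated. We draw on two earlier ideas. The first is the use, due to Ghys \cite{Ghys}, of iterated commutators of analytic maps close to the identity on slowly shrinking complex domains. It was developed in \cite{LR}, and applied to the involutions of affine cubic surfaces in \cite{RR}. The second is the self-improvement of approximations in the Solovay--Kitaev algorithm for compact Lie groups \cite{DN}.

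The paper has three sections. The first one, which involves no algebraic geometry, establishes the density criterion (Theorem \ref{thdense}). The second one constructs $X$ and proves Theorem \ref{thC}. The third one deduces Theorems \ref{thA} and \ref{thB}. In dimension three, it needs an additional argument to realize all knot types.

\tableofcontents

\section{Dense groups of volume preserving diffeomorphisms}

\subsection{Preliminaries}

\subsubsection{The tubes $Q_\rho$ and their norms}

Fix $n\geq 3$ and put $m=n+1$. Let $S\subset\R^m$ be the unit sphere, $\vol$ its volume form, and
$$Q=\{y\in\C^m \mid y\cdot y=1\},\qquad Q_\rho=\{y\in Q\mid |\mathrm{Im}\,y|<\sinh\rho\}.$$
The points of $Q_\rho$ are the vectors $u\cos\theta+v\sin\theta$, where $u,v\in\R^m$ are orthonormal and $|\mathrm{Im}\,\theta|<\rho$. For a real analytic map $f$ from $S$ to a Euclidean space, $\|f\|_\rho$ denotes the supremum on $Q_\rho$ of the norm of its holomorphic extension, and is infinite if there is no such extension. The supremum on $S$ is denoted by $\|f\|_0$.

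In this section, all the radii $\rho$ and $\rho-\delta$ lie in $[1,4]$, and $0<\delta<1$. The letters $c$ and $C$ denote positive constants which depend only on $n$ and may change from line to line.

We extend functions off $Q$ by composing them with the retraction $\pi(y)=y/\sqrt{y\cdot y}$. This retraction maps a ball of radius $2c\delta$ centered at any point of $Q_{\rho-\delta}$ into $Q_\rho$. Cauchy's inequalities thus give, for $y\in Q_{\rho-\delta}$ and $|v|\leq c\delta$,
\begin{equation}
\label{cauchy}
\begin{array}{c}
|df_y|\leq C\delta^{-1}\|f\|_\rho,\qquad |f(y+v)-f(y)|\leq C\delta^{-1}\|f\|_\rho\,|v|,\\[1mm]
|f(y+v)-f(y)-df_y(v)|\leq C\delta^{-2}\|f\|_\rho\,|v|^2.
\end{array}
\end{equation}

\begin{lemma}
\label{lemharm}
1) If $f$ is a polynomial of degree at most $d$, then $\|f\|_\rho\leq e^{\rho d}\|f\|_0$.

2) If $f=\sum f_d$ is the expansion of $f$ in spherical harmonics, then $\|f_d\|_0\leq C(d+1)^Ce^{-\rho d}\|f\|_\rho$.
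\end{lemma}

\noindent{\bf Proof:}
The first part is Bernstein's inequality for the trigonometric polynomials $\theta\mapsto f(u\cos\theta+v\sin\theta)$.

For the second part, fix $u\in S$. Let $g(\theta)$ be the mean of $f(u\cos\theta+v\sin\theta)$ over the unit vectors $v\perp u$. This function is even, $2\pi$-periodic, holomorphic and bounded by $\|f\|_\rho$ for $|\mathrm{Im}\,\theta|<\rho$. So on the real line it differs from a polynomial of degree less than $d$ in $\cos\theta$ by at most $Ce^{-\rho d}\|f\|_\rho$. Now $f_d(u)$ is the integral over $S$ of $g$, viewed as a function of the distance to $u$, against the reproducing kernel of the harmonics of degree $d$. This kernel is orthogonal to the polynomials of degree less than $d$. For the normalized measure, its $L^2$ norm is the square root of the dimension of the space of harmonics of degree $d$, which is at most $C(d+1)^C$. $\square$\\

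Summing the expansion and using (\ref{cauchy}), we get for every function $f$ of mean zero
\begin{equation}
\label{green}
\|\nabla\Delta^{-1}f\|_{\rho-\delta}\leq C\delta^{-C}\|f\|_\rho .
\end{equation}

\subsubsection{The spaces $V_d$}

Let $\mathcal V$ be the space of real analytic vector fields on $S$ with zero divergence, viewed as maps $S\to\R^m$. It is a Lie algebra for the bracket $\{Z,W\}=dZ(W)-dW(Z)$.

For $d\geq1$, let $V_d\subset\mathcal V$ be the space of polynomial fields $Z$ on $\R^m$ whose components are harmonic and homogeneous of degree $d$, and which satisfy $y\cdot Z=0$ and $\dv Z=0$. We use the classical description of the coclosed $1$-forms on the sphere \cite{Fol,IT}: each $V_d$ is an irreducible representation of $O(m)$, and $\bigoplus V_d$ is dense in the space of $L^2$ fields with zero divergence.

Consequently, if a smooth field $Z$ with zero divergence is expanded componentwise in spherical harmonics, then $Z=\sum_{d\geq1}Z_d$ with $Z_d\in V_d$. For $Z\in V_d$ we put
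$$|Z|_\rho=e^{\rho d}\|Z\|_0,$$
so that $\|Z\|_\rho\leq|Z|_\rho$. The next lemma says that brackets double the degree at a polynomial cost.

\begin{lemma}
\label{lembracket}
Let $M\geq2$, $1\leq d\leq 2M-1$ and $Z\in V_d$ with $|Z|_\rho\leq1$. Then $Z$ is a sum of at most $CM^C$ brackets $\{A,B\}$, where $A\in V_a$, $B\in V_b$, $a,b\leq M$ and $|A|_\rho,|B|_\rho\leq1$.
\end{lemma}

\noindent{\bf Proof:}
For a polynomial $H$ in $y'=(y_1,y_2,y_3)$, let $\xi_H$ be the field $y'\times\nabla H$, extended by zero in the other directions. If $H$ is harmonic and homogeneous of degree $d$, then $\xi_H\in V_d\otimes\C$. These are the Hamiltonian fields of the usual Poisson structure of $\R^3$, so that $\{\xi_H,\xi_K\}=\pm\,\xi_{dK(\xi_H)}$.

Choose $1\leq a,b\leq M$ with $a+b=d+1$. Put $z=y_1+iy_2$, $H=y_3z^{a-1}$ and $K=z^b$. Then
$$dK(\xi_H)=\det(y',\nabla H,\nabla K)=-ib\,z^d.$$
Taking imaginary parts, we see that $\xi=\xi_{\mathrm{Re}\,z^d}$ is a sum of two brackets $\{A,B\}$ with $A\in V_a$, $B\in V_b$ and $\|A\|_0,\|B\|_0\leq CM$. Moreover $\|\xi\|_0\geq 1$. Since the components of $\xi$ are spherical harmonics of degree $d$, this gives $\|\xi\|_{L^2}\geq cM^{-C}$.

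By Schur's lemma,
$$Z=\frac{\dim V_d}{\|\xi\|^2_{L^2}}\int_{O(m)}\langle Z,g\xi\rangle_{L^2}\;g\xi\;dg .$$
As $\|Z\|_0\leq e^{-\rho d}$, the field $Z$ lies in $CM^Ce^{-\rho d}$ times the convex hull of the fields $\pm g\xi$. By Carath\'eodory's theorem, $\dim V_d+1$ of these fields suffice. Hence $Z$ is a sum of at most $CM^C$ brackets $\{A,B\}$ such that
$$|A|_\rho\,|B|_\rho\leq CM^Ce^{\rho(a+b-d)}\leq CM^C.$$
We conclude by splitting each bracket into at most $CM^C$ equal terms and rescaling their two entries. $\square$

\subsection{Diffeomorphisms close to the identity}

Let $\mathcal G$ be the group of real analytic diffeomorphisms of $S$ which preserve $\vol$. For $h\in\mathcal G$, we write $\hat h=h-\id:S\to\R^m$.

\begin{lemma}
\label{lemcomp}
1) If $h_1,\dots,h_N\in\mathcal G$ and $a=\sum\|\hat h_j\|_\rho\leq c\delta$, then $h=h_1\cdots h_N$ satisfies
$$\Big\|\hat h-\sum\hat h_j\Big\|_{\rho-\delta}\leq C\delta^{-1}a^2,\qquad
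\Big\|\widehat{h^{-1}}+\sum\hat h_j\Big\|_{\rho-\delta}\leq C\delta^{-1}a^2.$$

2) Let $0<t\leq\eta\leq1$ with $t\leq c\delta$, and let $Z,W\in\mathcal V$ with $\|Z\|_\rho,\|W\|_\rho\leq1$. If $g,h\in\mathcal G$ satisfy $\|\hat g-tZ\|_\rho\leq t\eta$ and $\|\hat h-tW\|_\rho\leq t\eta$, then $k=ghg^{-1}h^{-1}$ satisfies
$$\|\hat k-t^2\{Z,W\}\|_{\rho-\delta}\leq C\delta^{-2}t^2\eta.$$

3) If $h\in\mathcal G$ and $a=\|\hat h\|_\rho\leq c\delta$, there is $Y\in\mathcal V$ such that $\|\hat h-Y\|_{\rho-\delta}\leq C\delta^{-C}a^2$.
\end{lemma}

\noindent{\bf Proof:}
1) By analytic continuation, each $h_j$ maps $Q_\rho$ into $Q$. The successive images of a point $y\in Q_{\rho-\delta/2}$ remain within distance $a$ of $y$. By (\ref{cauchy}), evaluating $\hat h_j$ at $y$ instead of at such an image causes an error of at most $C\delta^{-1}a\|\hat h_j\|_\rho$. This gives the first inequality, even on $Q_{\rho-\delta/2}$.

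If $c$ is small, then $d\hat h$ is small on $Q_{\rho-3\delta/4}$. The contraction principle, applied in charts of $Q$, shows that $h^{-1}$ extends to $Q_{\rho-\delta}$ and moves points by at most $a$. The second inequality follows from $\widehat{h^{-1}}=-\hat h\circ h^{-1}$ and (\ref{cauchy}).

2) We have $gh-hg=(\hat g\circ h-\hat g)-(\hat h\circ g-\hat h)$. By (\ref{cauchy}), on $Q_{\rho-\delta/2}$,
$$\hat g\circ h-\hat g=d\hat g(\hat h)+O(\delta^{-2}t^3)=t^2dZ(W)+O(\delta^{-2}t^2\eta),$$
and similarly for the other term. Thus $gh-hg=t^2\{Z,W\}+O(\delta^{-2}t^2\eta)$. Finally, $\hat k=(gh-hg)\circ(hg)^{-1}$. The map $(hg)^{-1}$ moves the points of $Q_{\rho-\delta}$ by at most $4t$, which changes $t^2\{Z,W\}$ by $O(\delta^{-2}t^3)$.

3) Since $h\cdot h=1$, the function $\nu=y\cdot\hat h$ equals $-\frac12\hat h\cdot\hat h$, so that $\|\nu\|_\rho\leq a^2$. The field $Y_0=\hat h-\nu y$ is tangent to $S$. The Jacobian of $h$ is $\det(I+\hat h\otimes y+d\hat h)$, and it equals $1$. Expanding the determinant, we get
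$$\dv Y_0+(n+1)\nu=O(\delta^{-2}a^2)\quad\text{on }Q_{\rho-\delta/2}.$$
By (\ref{green}), the field $Y=Y_0-\nabla\Delta^{-1}\dv Y_0$ has the required property. $\square$

\subsection{The density theorem}

Denote by $\SDiff_0(S)$ the group of time one maps of smooth time dependent vector fields with zero divergence. We say that a subgroup $\Gamma\subset\mathcal G$ has {\it property $P(\rho,M,t,\eta)$} if, for every $d\leq M$ and every $Z\in V_d$ with $|Z|_\rho\leq1$, there is $h\in\Gamma$ such that
$$\|\hat h-tZ\|_\rho\leq t\eta .$$

\begin{theo}
\label{thdense}
There is $\eta_0>0$, depending only on $n$, with the following property. If a subgroup $\Gamma\subset\mathcal G$ satisfies $P(2,2,t,\eta_0)$ for some $0<t\leq\eta_0$, then its closure in the $C^\infty$ topology contains $\SDiff_0(S)$.
\end{theo}

The hypothesis only concerns the finite dimensional spaces $V_1$ and $V_2$, at one scale and with a fixed accuracy. The proof has two steps. Commutators first give access to fields of high degree. These fields are then used to cancel the errors made in degrees one and two.

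\begin{lemma}
\label{lemdouble}
There is a constant $C_1$ such that the following holds, with $\Lambda=(C_1/\delta)^{C_1}$. Assume that $\Gamma$ has property $P(\rho,M,t,\eta)$, where $M\geq2$, $\delta\leq 1/(2M)$ and $0<t\leq\eta\leq1/\Lambda$. Then:

1) $\Gamma$ has property $P(\rho-\delta,M,T,\Lambda\eta)$ for every $T\in[t,\eta]$.

2) $\Gamma$ has property $P(\rho-\delta,2M-1,t^2,\Lambda\eta)$.
\end{lemma}

\noindent{\bf Proof:}
For $C_1$ large, the inequality $\eta\leq1/\Lambda$ implies all the smallness assumptions of Lemma \ref{lemcomp} which are needed below.

1) Let $Z\in V_d$ with $d\leq M$ and $|Z|_{\rho-\delta}\leq1$. Then $|Z|_\rho\leq e^{1/2}<2$. Put $N=\lceil 2T/t\rceil\leq 3T/t$. Choose $h\in\Gamma$ with $\|\hat h-\frac TNZ\|_\rho\leq t\eta$. By Lemma \ref{lemcomp},
$$\|\widehat{h^N}-TZ\|_{\rho-\delta}\leq 3T\eta+C\delta^{-1}T^2\leq \Lambda T\eta.$$

2) Let $Z\in V_d$ with $d\leq 2M-1$ and $|Z|_{\rho-\delta}\leq1$. Then $|Z|_\rho<3$. By Lemma \ref{lembracket}, $Z=\sum_{j=1}^N\{A_j,B_j\}$, where $N\leq C\delta^{-C}$ and the hypothesis applies to all the $A_j$ and $B_j$. Part 2) of Lemma \ref{lemcomp} provides commutators $k_j\in\Gamma$ with
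$$\|\hat k_j-t^2\{A_j,B_j\}\|_{\rho-\delta/2}\leq C\delta^{-2}t^2\eta,\qquad \|\hat k_j\|_{\rho-\delta/2}\leq C\delta^{-2}t^2.$$
Their product $k$ satisfies $\|\hat k-t^2Z\|_{\rho-\delta}\leq CN\delta^{-2}t^2\eta+CN^2\delta^{-5}t^4\leq\Lambda t^2\eta$. $\square$

\begin{prop}
\label{propnewton}
Let $\eta$ be small enough in terms of $n$, and put $\ell=\log(1/\eta)$. If $\Gamma$ has property $P(\rho,2,t,\eta)$ with $\frac32\leq\rho\leq2$ and $0<t\leq\eta$, then it has property $P(\rho-3/\ell,\,2,\,\eta^2,\,\eta^{3/2})$.
\end{prop}

\noindent{\bf Proof:}
Choose the integer $k$ with $\ell^2\leq2^k<2\ell^2$, and put $M=2^k+1$ and $\delta=1/(2M)$. We write $A\lesssim B$ if $A\leq \exp(C(\log \ell)^2)\,B$. Thus $\Lambda^{k+1}\lesssim1$, while $\exp(C(\log\ell)^2)$ is smaller than any fixed negative power of $\eta$ when $\eta$ is small.

Apply $k$ times part 2) of Lemma \ref{lemdouble}, and then part 1). Since $t^{2^k}\leq\eta^4$, we find that
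\begin{equation}
\label{allscales}
P(\rho_1,M,T,\eta')\ \text{ holds for every } T\in[\eta^4,\eta],
\end{equation}
where $\rho_1=\rho-(k+1)\delta$ and $\eta'=\Lambda^{k+1}\eta\lesssim\eta$. Put $\rho_2=\rho_1-\delta$ and $\rho'=\rho-3/\ell$. For $\eta$ small, we have $\rho'\leq\rho_2-2/\ell\leq\rho_2-\delta$.

Let $T=\eta^2$, and let $Z\in V_d$ with $d\leq2$ and $|Z|_{\rho'}\leq1$. Then $|Z|_{\rho_1}\leq2$. By (\ref{allscales}) at the scale $2T$, there is $h\in\Gamma$ with $\|\hat h-TZ\|_{\rho_1}\lesssim T\eta$. By part 3) of Lemma \ref{lemcomp}, there is then $W\in\mathcal V$ such that
$$\|\hat h-T(Z+W)\|_{\rho_2}\lesssim T^2,\qquad \|W\|_{\rho_2}\lesssim\eta.$$
Expand $W=\sum W_d$ with $W_d\in V_d$. Lemma \ref{lemharm} gives $|W_d|_{\rho_2}\leq Cd^C\|W\|_{\rho_2}$.

We first cancel the terms of degree $d\leq M$. Since $\delta M\leq1$, there is a number $s$ with $\eta\leq s\lesssim\eta$ such that $|W_d|_{\rho_1}\leq s$ for all $d\leq M$. We apply (\ref{allscales}) at the scale $Ts$ to the fields $-W_d/s$. This gives $h_1,\dots,h_M\in\Gamma$ with
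$$\|\hat h_d+TW_d\|_{\rho_1}\leq Ts\eta'\lesssim T\eta^2.$$
By part 1) of Lemma \ref{lemcomp}, the product $g=hh_1\cdots h_M\in\Gamma$ satisfies
$$\Big\|\hat g-TZ-T\sum_{d>M}W_d\Big\|_{\rho'}\lesssim T\eta^2+T^2\lesssim T\eta^2.$$

The remaining terms are small on the smaller tube. Indeed, since $M\geq\ell^2$,
$$\Big\|\sum_{d>M}W_d\Big\|_{\rho'}\lesssim\eta\sum_{d>M}d^Ce^{-2d/\ell}\leq\eta\,e^{-\ell}\sum_{d\geq1}d^Ce^{-d/\ell}\lesssim\eta^2.$$
Hence $\|\hat g-TZ\|_{\rho'}\lesssim T\eta^2$. For $\eta$ small, this implies $\|\hat g-TZ\|_{\rho'}\leq T\eta^{3/2}$. $\square$\\

\noindent{\bf Proof of Theorem \ref{thdense}:}
Put $\eta_j=\eta_0^{(3/2)^j}$. We have $\sum_j3/\log(1/\eta_j)=9/\log(1/\eta_0)$, which is at most $\frac12$ for $\eta_0$ small. So Proposition \ref{propnewton} can be iterated indefinitely. It yields $P(\rho_j,2,t_j,\eta_j)$ for all $j$, with $\frac32\leq\rho_j\leq 2$ and $t_j\leq\eta_j$.

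Let $Z=\sum_{d\leq M}Z_d$ be a finite sum, with $Z_d\in V_d$ and $|Z_d|_2\leq1$. For $j$ large, we apply part 2) of Lemma \ref{lemdouble} a fixed number of times, with a fixed small $\delta$, so as to reach the degree $M$. We then multiply the elements of $\Gamma$ associated with the $Z_d$. We obtain $g_j\in\Gamma$ and $\tau_j\to0$ such that $\|\hat g_j/\tau_j-Z\|_{9/8}\to0$.

By the convergence of Euler's method, for every small $s>0$ the iterates $g_j^{\lfloor s/\tau_j\rfloor}$ converge uniformly on $Q_1$ to the time $s$ map of $Z$. They therefore converge on $S$ in the $C^\infty$ topology. The closure $\overline\Gamma$ is a group, so it contains the flows of all the fields of $\bigoplus V_d$.

The expansion of a smooth field in spherical harmonics converges in the $C^\infty$ topology. Thus $\overline\Gamma$ contains the flows of all smooth fields with zero divergence. Finally, the time one map of a time dependent field $Z_s$ is the $C^\infty$ limit, as $N\to\infty$, of the ordered product of the time $1/N$ maps of the fields $Z_{j/N}$. $\square$

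\section{The Calabi--Yau manifolds $X$}

\subsection{Statement of the result}

Let $x_1,\dots,x_m$ be affine coordinates on $P=(\PP^1)^m$, where $m=n+1$. The sections of $\mathcal O(d)=\mathcal O(d,\dots,d)$ are the polynomials of degree at most $d$ in each variable.

Let $X=\{F=0\}$ be a smooth hypersurface defined by a section $F$ of $\mathcal O(2)$. By the adjunction formula and the Lefschetz theorem, $X$ is a Calabi--Yau manifold. Its canonical bundle is trivialized by the residue $\Omega$ of $dx_1\wedge\dots\wedge dx_m/F$. When $F$ is real, $\Omega$ restricts to a volume form on $X(\R)$.

Write $F=a_jx_j^2+b_jx_j+c_j$, where $a_j,b_j,c_j$ do not depend on $x_j$. The involution
$$\sigma_j:\ x_j\mapsto-x_j-b_j/a_j,\qquad x_l\mapsto x_l\quad(l\neq j)$$
preserves $F$. It induces a birational involution of $X$ which changes $\Omega$ into $-\Omega$.

\begin{theo}
\label{thX}
Let $k\geq1$ and $n\geq3k$. There is a smooth hypersurface $X\subset(\PP^1)^{n+1}$ of degree $(2,\dots,2)$, defined over $\Q$, with the following properties.

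1) It contains a subvariety $Y$ isomorphic over $\Q$ to $(\PP^1)^k$.

2) The real locus $X(\R)$ is diffeomorphic to $S^n$, and the $\sigma_j$ are defined at all its points.

3) The closure in $\mathrm{Diff}(X(\R))$ of the group generated by the $\sigma_j$ contains the group $\SDiff_0(X(\R))$ associated with $\Omega$.
\end{theo}

\subsection{Construction of $X$}

\subsubsection{The curves $C_\epsilon$}

We start from two complex conjugate lines meeting at a real point, and we smooth this point into a small real oval. Let $C_\epsilon$ be the projective closure of the conic
$$U_1+U_2+U_3=0,\qquad U_1^2+U_2^2+U_3^2=2\epsilon^2.$$
If $\epsilon\in\Q^*$, it contains the point $(\epsilon,-\epsilon,0)$, so that it is isomorphic to $\PP^1$ over $\Q$. Take the indices modulo $3$, put $\omega=e^{2i\pi/3}$, and write $U_j=(\omega^js+\omega^{-j}s')/\sqrt3$. The conic becomes $ss'=\epsilon^2$, and the real structure exchanges $s$ and $s'$. We map it to $(\PP^1)^3$ by
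$$x_j=U_j/q_j,\qquad q_j=1+U_{j+1}-U_{j+2}.$$
For a trilinear polynomial $H$, let $r_\epsilon(H)$ be the restriction of $q_1q_2q_3H(x)$ to the conic. It belongs to the seven dimensional space of cubic polynomials on $C_\epsilon$, which has the basis $1,s^p,s'^p$ with $p=1,2,3$. In this basis, $r_\epsilon$ depends polynomially on $\epsilon^2$.

\begin{lemma}
\label{lemG}
For $\epsilon$ small, $r_\epsilon$ is surjective. Moreover, there are real sections $G_\epsilon$ of $\mathcal O(2,2,2)$, depending analytically on $\epsilon^2$, such that:

1) $G_\epsilon$ vanishes on the image of $C_\epsilon$, and $G_\epsilon(0)=-2\epsilon^2+O(\epsilon^4)$.

2) $G_0=x_1^2+x_2^2+x_3^2+O(|x|^3)$, and the coefficient $\kappa$ of $x_1x_2x_3$ in $G_0$ is not zero.

3) The function $G_0/\prod(1+x_j^2)$ is positive on $\PP^1(\R)^3\setminus\{0\}$.
\end{lemma}

\noindent{\bf Proof:}
Put $\xi_j=\sqrt3\,x_j$ and $u_j=\omega^js$. On the branch $s'=0$ of $C_0$, we have $q_j=1+iu_j$ and $\xi_j=u_j/q_j$. On this branch, $r_0$ is therefore given by
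$$1\mapsto1-is^3,\quad \xi_j\mapsto u_j-iu_j^2-s^3,\quad \xi_{j+1}\xi_{j+2}\mapsto u_j^2+is^3,\quad\xi_1\xi_2\xi_3\mapsto s^3.$$
On the other branch, it is given by the conjugate formulas. It follows that the polynomials
$$H_1=\tfrac13\sum\omega^{-j}(\xi_j-i\xi_{j+1}\xi_{j+2}),\quad H_2=\tfrac13\sum\omega^j\xi_{j+1}\xi_{j+2},\quad H_3=\tfrac12\xi_1\xi_2\xi_3-\tfrac i6\sum\xi_{j+1}\xi_{j+2},$$
$$D=1+\tfrac13\sum\xi_{j+1}\xi_{j+2},\qquad L=x_1+x_2+x_3+9x_1x_2x_3$$
satisfy
\begin{equation}
\label{images}
r_0(H_p)=s^p,\qquad r_0(\overline H_p)=s'^p,\qquad r_0(D)=1,\qquad r_0(L)=0.
\end{equation}
So $r_0$ is surjective, and so is $r_\epsilon$ for $\epsilon$ small. Hence $H_p$, $D$ and $L$ extend to analytic families in $\epsilon^2$ which satisfy (\ref{images}) for $r_\epsilon$, with $D$ and $L$ real. For a small real constant $\gamma$, we put
$$G_\epsilon=2\sum_{p=1}^3\big(H_p\overline H_p-\epsilon^{2p}D^2\big)+\tfrac13L^2+\gamma\,x_1x_2L.$$

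The first part follows from (\ref{images}) and from $ss'=\epsilon^2$. The quadratic part of $G_0$ is
$$\tfrac23\Big|\sum\omega^{-j}x_j\Big|^2+\tfrac13\Big(\sum x_j\Big)^2=\sum x_j^2.$$
The coefficient $\kappa$ is a constant plus $\gamma$, so we can choose $\gamma$ arbitrarily small with $\kappa\neq0$.

Finally, at $\epsilon=0$ the seven polynomials $\mathrm{Re}\,H_p$, $\mathrm{Im}\,H_p$ and $L$ are linearly independent, by (\ref{images}). They form a basis of the trilinear polynomials vanishing at the origin. So they have no other common zero in $(\PP^1)^3$, and $x_1x_2$ is a linear combination of them. For $\gamma$ small, $G_0$ is a positive definite quadratic form in these seven sections. This proves the third part. $\square$

\subsubsection{The hypersurfaces $X_\epsilon$}
\label{subsubX}

From now on, $\epsilon$ is a small positive rational number and $\lambda=\sqrt{2k}\,\epsilon$. Since $r_\epsilon$ is surjective, the map $C_\epsilon\to(\PP^1)^3$ is a morphism, and the trilinear polynomials embed $C_\epsilon$ as a rational normal curve of degree six.

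Group the first $3k$ coordinates of $P$ into triples $x^{(1)},\dots,x^{(k)}$. Since $m>3k$, the coordinate $x_m$ belongs to none of them. Put
$$Y_\epsilon=C_\epsilon^k\times\{0\}\subset P.$$
In the Segre embedding of $P$, the variety $Y_\epsilon$ is a Segre--Veronese variety in its linear span, so its ideal sheaf is generated by quadrics. Hence $\mathcal I_{Y_\epsilon}(2)$ is globally generated on $P$.

A general section of this sheaf defines a smooth hypersurface. Away from $Y_\epsilon$, this is Bertini's theorem. Along $Y_\epsilon$, the twisted conormal bundle is globally generated and has rank $m-k>\dim Y_\epsilon$, so a general section of it vanishes nowhere.

Let $g_\epsilon=G_\epsilon/\prod_{j=1}^3(1+x_j^2)$. The polynomial
$$F_\epsilon=\prod_{j=1}^m(1+x_j^2)\,\Big(\sum_{l=1}^kg_\epsilon(x^{(l)})+\sum_{j>3k}\frac{x_j^2}{1+x_j^2}\Big)+\lambda\,x_m(x_1+\dots+x_n)$$
is a real section of $\mathcal I_{Y_\epsilon}(2)$. This sheaf is defined over $\Q$. We can therefore choose a section $F'_\epsilon$ of it, with rational coefficients within $\epsilon^4$ of those of $F_\epsilon$, such that $X_\epsilon=\{F'_\epsilon=0\}$ is smooth. We shall see that $X=X_\epsilon$ and $Y=Y_\epsilon$ satisfy Theorem \ref{thX} for $\epsilon$ small. Property 1) holds by construction.

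By Lemma \ref{lemG}, the function $F_0/\prod(1+x_j^2)$ is positive on $\PP^1(\R)^m\setminus\{0\}$, and $F_0=|x|^2+O(|x|^3)$. Moreover,
$$F'_\epsilon=F_0-\lambda^2+\lambda\,x_m(x_1+\dots+x_n)+R_\epsilon,$$
where the coefficients of $R_\epsilon$ are $O(\lambda^2)$ and its constant term is $O(\lambda^4)$. It follows that $X_\epsilon(\R)$ is contained in a ball $|x|\leq C\lambda$.

In the rescaled coordinates $y=x/\lambda$, the equation of $X_\epsilon$ is
\begin{equation}
\label{rescaled}
\Phi(y)=\lambda^{-2}F'_\epsilon(\lambda y)=y\cdot y-1+\lambda\,\Pi(y)+O(\lambda^2).
\end{equation}
Here $\Pi$ is the sum of the cubic part of $F_0$, of $y_m(y_1+\dots+y_n)$, and of a linear form with bounded coefficients. In this formula and below, the remainders are holomorphic and uniform on bounded subsets of $\C^m$.

Thus $X_\epsilon(\R)$ is a small perturbation of the unit sphere $S$. The coefficient of $y_j^2$ in $\Phi$ is $1+O(\lambda)$, so $\sigma_j$ is defined along $X_\epsilon(\R)$. This proves property 2).

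\subsection{Proof of Theorem \ref{thX}}

It remains to prove property 3). We work in the coordinates $y$. Let $R_{jl}=y_j\partial_l-y_l\partial_j$. For $j\neq l$, let $\beta_{jl}$ be the coefficient of $y_jy_l$ in $\Pi$, viewed as a polynomial in $y_j,y_l$ with coefficients depending on the other variables. The cubic part of $F_0$ is a sum of polynomials in the separate triples, so that
\begin{equation}
\label{betas}
\beta_{jm}=1\quad(j<m),\qquad\beta_{12}=\kappa\,y_3.
\end{equation}

\begin{lemma}
\label{lemfirst}
There is a real analytic diffeomorphism $\Psi:S\to X_\epsilon(\R)$ such that $\Psi^*\Omega$ is a constant multiple of $\vol$, and such that the maps $\tau_{jl}=\Psi^{-1}(\sigma_j\sigma_l)^2\Psi\in\mathcal G$ satisfy
$$\|\hat\tau_{jl}-2\lambda\beta_{jl}R_{jl}\|_3=O(\lambda^2).$$
\end{lemma}

\noindent{\bf Proof:}
Let $p_j$ be the coefficient of $y_j$ in $\Pi$, viewed as a polynomial in $y_j$. By (\ref{rescaled}), $\sigma_j$ maps $y_j$ to $-y_j-\lambda p_j+O(\lambda^2)$. We compose four such maps, and display only the variables $y_j$ and $y_l$. Up to $O(\lambda^2)$, the map $(\sigma_j\sigma_l)^2$ adds $\lambda(p_l(y_j)-p_l(-y_j))$ to $y_l$ and $\lambda(p_j(-y_l)-p_j(y_l))$ to $y_j$. Since $\Pi$ has degree at most two in each variable, this means that
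\begin{equation}
\label{twist}
(\sigma_j\sigma_l)^2=\id+2\lambda\beta_{jl}R_{jl}+O(\lambda^2).
\end{equation}

By the implicit function theorem, there is a holomorphic function $\mu=1+O(\lambda)$ on $Q_4$, real on $S$, such that $\Psi_0(y)=\mu(y)y$ lies on $X_\epsilon$. The form $\Psi_0^*\Omega$ is a constant multiple of $(1+f)\vol$, where $f$ has mean zero and $\|f\|_4=O(\lambda)$.

We now use Moser's method \cite{Mos}. Let $\Theta$ be the time one map of the time dependent field $-\nabla\Delta^{-1}f/(1+tf)$. Then $\Theta^*((1+f)\vol)=\vol$. By (\ref{green}), both $\Theta$ and $\Theta^{-1}$ extend to $Q_{7/2}$, where they are $\id+O(\lambda)$. We put $\Psi=\Psi_0\Theta$.

We have $\Psi=\id+O(\lambda)$. Its inverse is the restriction of $\Theta^{-1}\pi$, which is holomorphic and equal to $\pi+O(\lambda)$ on a fixed neighborhood of the closure of $Q_3$ in $\C^m$. The field $R_{jl}$ is tangent to $Q$, so $d\pi$ fixes it along $Q$. The estimate now follows from (\ref{twist}). $\square$\\

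Let $\Gamma_\epsilon\subset\mathcal G$ be the group of the maps $\Psi^{-1}\sigma\Psi$, where $\sigma$ is a word of even length in the $\sigma_j$. Let $\mathfrak h$ be the set of fields $Z\in\bigoplus V_d$ with the following property: for every $a\in\R$ and every $\rho\in[2,3)$, there are $h_\epsilon\in\Gamma_\epsilon$ such that
$$\|\hat h_\epsilon-\sqrt\lambda\,aZ\|_\rho=o(\sqrt\lambda)\quad\text{as }\epsilon\to0.$$

\begin{lemma}
\label{lemh}
The set $\mathfrak h$ is a Lie algebra, and it contains $V_1$ and $V_2$.
\end{lemma}

\noindent{\bf Proof:}
By part 1) of Lemma \ref{lemcomp}, $\mathfrak h$ is a vector space. Let $Z\in\bigoplus V_d$, and suppose that for every $\rho\in[2,3)$ there are $h_\epsilon\in\Gamma_\epsilon$ with $\|\hat h_\epsilon-\lambda Z\|_\rho=o(\lambda)$. Then $Z\in\mathfrak h$: it suffices to raise $h_\epsilon$ to the power $\lfloor a/\sqrt\lambda\rfloor$ and to use the same lemma.

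By part 2) of Lemma \ref{lemcomp} with $t=\sqrt\lambda$, this observation applies to the bracket of two small enough elements of $\mathfrak h$. So $\mathfrak h$ is a Lie algebra. By Lemma \ref{lemfirst} and (\ref{betas}), the observation also shows that $\mathfrak h$ contains the fields $R_{jm}$ and $y_3R_{12}$.

The fields $R_{jm}$ generate $V_1=\mathfrak{so}(m)$. Hence $\mathfrak h$ contains the span of the orbit of $y_3R_{12}\in V_2$ under $SO(m)$. The reflection $y_3\mapsto-y_3$ changes this field into its opposite, so this span is stable under $O(m)$. By irreducibility, it is $V_2$. $\square$\\

\noindent{\bf End of the proof of Theorem \ref{thX}:}
Cover the unit balls of $V_1$ and $V_2$ for the norm $|\cdot|_2$ by finitely many balls of radius $\eta_0/2$, and apply Lemma \ref{lemh} to their centers. For $\epsilon$ small, $\Gamma_\epsilon$ has property $P(2,2,\sqrt\lambda,\eta_0)$, and $\sqrt\lambda\leq\eta_0$. We fix such an $\epsilon$. By Theorem \ref{thdense}, the closure of $\Gamma_\epsilon$ contains $\SDiff_0(S)$. Conjugating by $\Psi$, we obtain property 3). This also proves Theorem \ref{thC}. $\square$

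\section{Approximation by regular maps}

\subsection{Moving an embedding}

Let $X$ and $Y$ be as constructed in the previous section.

\begin{prop}
\label{propmove}
Let $N$ be a closed manifold of dimension at most $n-2$, and let $f_0,f_1:N\to X(\R)$ be isotopic embeddings. Then $f_1$ is a $C^\infty$ limit of maps $\sigma\circ f_0$, where $\sigma$ is a word in the involutions $\sigma_j$.
\end{prop}

\noindent{\bf Proof:}
By Theorem \ref{thX}, it suffices to find $g\in\SDiff_0(X(\R))$ with $g\circ f_0=f_1$. Let $(f_t)$ be an isotopy. Let $\alpha_t$ be the contraction of $\Omega$ with $\partial_tf_t$. It is a form of degree $n-1$ on $X(\R)$, defined at the points of $f_t(N)$.

Choose local coordinates $z_1,\dots,z_n$, depending smoothly on $t$, in which $f_t(N)$ is given by $z_l=0$ for all $l>\dim N$. Since $n-1>\dim N$, each monomial of $\alpha_t$ can be written $a\,dz_l\wedge dz_I$ with $l>\dim N$, where $a$ is a function of the first $\dim N$ coordinates. The sum of the corresponding forms $a\,z_l\,dz_I$ vanishes along $f_t(N)$, and its differential equals $\alpha_t$ there.

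These two properties are preserved under gluing by a partition of unity. We get forms $\beta_t$ on $X(\R)$ with $d\beta_t=\alpha_t$ along $f_t(N)$. The vector field whose contraction with $\Omega$ is $d\beta_t$ has zero divergence and extends $\partial_tf_t$. Its time one map is the required $g$. $\square$\\

The words $\sigma$ are birational maps over $\Q$ which are defined at every real point. So if $f_0$ is regular, then so is $\sigma\circ f_0$. If $f_0$ is induced by a morphism $\PP^1\to X$ over $\Q$, then so is $\sigma\circ f_0$, because a rational map from $\PP^1$ to a projective variety is a morphism.

\subsection{Proof of Theorem \ref{thB}, and of Theorem \ref{thA} for $n\geq4$}

We use three theorems of Whitney \cite{Wh1,Wh2}, for a closed manifold $N$ of dimension at most $w$, where $w\geq1$. It embeds in $\R^{2w}$. If $n\geq2w+1$, the embeddings are dense among the smooth maps $N\to S^n$. If $n\geq2w+2$, any two embeddings $N\to S^n$ are isotopic.

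Let $n\geq4$, and let $k\geq 1$ be any integer with $3k\leq n$. A factor of $Y\cong(\PP^1)^k$ provides a morphism $\PP^1\to X$ over $\Q$ which embeds $\PP^1(\R)$. By Proposition \ref{propmove}, every embedded loop is a limit of morphisms over $\Q$, and therefore so is every smooth loop. This proves Theorem \ref{thA} for $n\geq4$.

For Theorem \ref{thB}, we take $k=2w$. The real locus of $W$ is contained in an affine open subset of $W$. By the Weierstrass theorem, an embedding $W(\R)\to\R^k$ can thus be approximated in the $C^1$ topology by a regular map, which is still an embedding. Composing with $\R^k\subset Y(\R)\subset X(\R)$, we get a regular embedding $f_0:W(\R)\to X(\R)$. Since $n\geq6w\geq2w+2$, every smooth map $W(\R)\to X(\R)$ is a limit of embeddings isotopic to $f_0$. We conclude by Proposition \ref{propmove}. $\square$

\subsection{Proof of Theorem \ref{thA} for $n=3$}

Here $k=1$ and $X(\R)$ is a three-sphere. Embedded loops are still dense, but they are no longer all isotopic. To change the knot type, we use fiberwise multiplication in a genus one fibration. Such maps are a classical source of rational curves, see \cite{BT}.

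\begin{lemma}
\label{lemphi}
There are an unknotted open solid torus $U\subset X(\R)$ and a rational map $\phi:X\dashrightarrow X$ over $\Q$, defined along $U$, which induces an orientation preserving covering $U\to U$ of degree three.
\end{lemma}

\noindent{\bf Proof:}
Consider the projection $(x_3,x_4):X\to\PP^1\times\PP^1$. Over a dense open set $B^0$, it is a smooth family of curves $E$ of bidegree $(2,2)$, hence of genus one. Let $D$ be the restriction of $\mathcal O(1,0)$ to $E$, which has degree two. For $a\in E$, let $\phi(a)\in E$ be the unique point such that $\phi(a)+D$ is linearly equivalent to $3a$. This defines a morphism over $B^0$, with rational coefficients.

By (\ref{rescaled}), for $\epsilon$ small the real fibers over the disc $y_3^2+y_4^2<\frac12$ are circles, which are $C^1$ close to round circles. Choose a smaller disc inside this one and inside $B^0(\R)$, and let $U$ be its preimage in $X(\R)$. This is an unknotted solid torus. Once a real origin is chosen on one of its fibers $E$, the circle $E(\R)$ is a group, on which $\phi$ has the form $a\mapsto3a-b$. Since $\phi$ preserves each fiber, the result follows. $\square$\\

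Let $\mathcal K$ be the set of oriented knot types of the embeddings $\PP^1(\R)\to X(\R)$ which are induced by morphisms over $\Q$. It is not empty, since $X$ contains $Y\cong\PP^1$. By Proposition \ref{propmove}, every embedding whose type belongs to $\mathcal K$ is a limit of morphisms over $\Q$. Any two knots are related by a sequence of crossing changes. So Theorem \ref{thA} for $n=3$ follows from the next proposition.

\begin{prop}
If a knot $K$ is obtained by one crossing change from a knot $K_1$ whose type belongs to $\mathcal K$, then the type of $K$ belongs to $\mathcal K$.
\end{prop}

\noindent{\bf Proof:}
The crossing change is described by an embedded disc $\Delta$, which meets $K_1$ along an arc of $\partial\Delta$ and transversally at one interior point. The knot $K$ is obtained by replacing this arc with the rest of $\partial\Delta$. We view $\Delta$ as a thin band around a path $\alpha$, which joins the boundary arc to the interior point.

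After an ambient isotopy, we may assume that $K_1$ lies in a small ball $B\subset U$, and that $\alpha$ lies in $B$ except for one short unknotted arc outside $B$. We replace this short arc by an arc of $U\setminus B$ which runs once along the core of $U$. As this core is unknotted, the new arc is still unknotted in the ball complementary to $B$. So the replacement is realized by an ambient isotopy which fixes $B$, and it does not change the type of $K$. Taking the band thin enough, we now have $K_1\cup\Delta\subset U$. Moreover, the path $\alpha$, closed up inside $B$, generates $\pi_1(U)$.

The preimage of $B$ under the covering $\phi:U\to U$ consists of three disjoint balls. Let $\widetilde K_1$ be the lift of $K_1$ to one of them. It has the same type as $K_1$, because $\phi$ maps this ball onto $B$ by an orientation preserving diffeomorphism.

Let $\widetilde\Delta$ be the lift of $\Delta$ which is attached to $\widetilde K_1$ along an arc. The lift of $\alpha$ ends in another of the three balls. Hence $\widetilde\Delta$ meets $\widetilde K_1$ only along that arc. Pushing the arc across $\widetilde\Delta$, we obtain a knot $\widetilde K\subset U$ which is isotopic to $\widetilde K_1$, and which $\phi$ maps diffeomorphically onto $K$.

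Since the type of $\widetilde K$ belongs to $\mathcal K$, a parametrization of $\widetilde K$ is a $C^\infty$ limit of morphisms $f_j:\PP^1\to X$ over $\Q$. For $j$ large, $f_j(\PP^1(\R))\subset U$. The rational maps $\phi\circ f_j$ then extend to morphisms $\PP^1\to X$ over $\Q$, which converge on $\PP^1(\R)$ to a parametrization of $K$. For $j$ large, they induce embeddings of the same type as $K$. $\square$

\begin{rem}
We do not settle the case of surfaces. On a two-sphere, the area enclosed by an embedded loop is invariant under area preserving diffeomorphisms, so that Proposition \ref{propmove} has no analogue. Whether a real K3 surface can have the loop approximation property is left open here.
\end{rem}

\end{document}
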